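\documentclass[a4paper,11pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage{hyperref}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{enumitem}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\haus}{\mathcal{H}}
\newcommand{\leb}{\mathcal{L}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\wt}[1]{\mathord{\lVert #1 \rVert}}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
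\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Second order rectifiability and strong solutions]{Second order rectifiability of varifolds and the strong solution property of Brakke flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a family of rectifiable varifolds with integrable first variation and integrable generalized velocity is covered almost everywhere by countably many graphs which are twice continuously differentiable in space and once in time. It follows that every integral Brakke flow with forcing term in $L^2$ solves the forced mean curvature flow equation pointwise almost everywhere, in any codimension and with any multiplicity. The main step is a second order form of Allard's rectifiability theorem: for an arbitrary varifold of locally bounded first variation, the set of points of positive density is $C^2$ rectifiable. This removes the integrality assumption from Menne's theorem. We also obtain a uniform version of this result and its analogue for anisotropic hypersurfaces.
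\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $u$ be a vector field in $\R^n$. A family of $k$-dimensional submanifolds moves by mean curvature with forcing term $u$ if its normal velocity $v$ and its mean curvature vector $h$ are related by
\begin{equation}
\label{eq:law}
v = h + u^\perp,
\end{equation}
where $u^\perp$ is the normal component of $u$. Singularities are unavoidable in this evolution, and Brakke \cite{Bra78} proposed to replace the submanifolds by varifolds $V_t$. In his formulation, a vector field $v$ is a velocity of $\{V_t\}$ if
\begin{equation}
\label{eq:Brakke}
\wt{V_{t_2}}(\phi(\cdot,t_2)) - \wt{V_{t_1}}(\phi(\cdot,t_1)) \leq \int_{t_1}^{t_2}\!\int \bigl((\nabla\phi - \phi h)\cdot v + \partial_t\phi\bigr)\,d\wt{V_t}dt
\end{equation}
for all $t_1<t_2$ and all non-negative compactly supported $C^1$ functions $\phi$. One speaks of a Brakke flow with forcing term $u$ when this holds with $v = h+u^\perp$. Here $h$ is defined by integration by parts and $v$ by an inequality. It is therefore a basic question whether \eqref{eq:law} is true as a differential equation, that is, whether $v$ is the speed at which the surfaces move and $h$ is the trace of their second derivatives.

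For flows with forcing term, the known answers concern graphs. Kasai and Tonegawa \cite{KT14} proved that a unit density flow with $u \in L^{p,q}$, $k/p+2/q<1$, is a $C^{1,\zeta}$ graph near almost every point; see also \cite{ST24}. Such a graph is a classical solution if $u$ is H\"older continuous \cite{Ton14}. Mori, Tomimatsu, and Tonegawa \cite{MTT23} treated forcing terms in $L^{p,q}$ for hypersurfaces, under an extra hypothesis on the time derivative. Motegi \cite{Mot25} then showed that, if $V_t$ is the graph of a function $f$ with $f$ and $\nabla f$ continuous and if $h,v\in L^2$, then $\partial_tf,\nabla^2f\in L^2_\loc$ and $v$ is the normal velocity of the graph.

A general flow, however, need not be a graph near a typical point. Brakke \cite[6.1]{Bra78} constructed an integral varifold with bounded mean curvature whose singular set has positive measure, and this is a static flow with bounded forcing term $u=-h$. Without graphs, the available information is of first order. Mugnai and R\"oger \cite{MR08} showed that $(v,1)$ is tangent to the space-time measure $d\mu = d\wt{V_t}dt$ at almost every point where $\mu$ has a tangent plane. Liu and Workman \cite{LW26} proved parabolic rectifiability for flows without forcing term.

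In this paper we answer the question with no assumption of graphicality, unit density, or subcritical forcing. The following is contained in Theorem \ref{thm:flow} and Corollary \ref{cor:forcing}.

\begin{introthm}
\label{thm:A}
Let $\{V_t\}$ be a family of rectifiable $k$-varifolds satisfying \eqref{eq:Brakke} with $h,v\in L^2_\loc(\mu)$. Then $\mu$ is concentrated on the graphs of countably many functions $f_i$ for which $f_i$, $\nabla f_i$, $\nabla^2f_i$, and $\partial_tf_i$ are continuous, and $v^\perp$ is the normal velocity of these graphs $\mu$-almost everywhere. If the densities of the $V_t$ are bounded away from zero, then $h^\perp$ is the mean curvature of these graphs $\mu$-almost everywhere. In particular, an integral Brakke flow with forcing term in $L^2_\loc(\mu)$ satisfies \eqref{eq:law} in the classical sense $\mu$-almost everywhere.
\end{introthm}

The difficulty is already present at a fixed time. Allard \cite{All72} proved that, if a varifold has locally bounded first variation, then its points of positive density are covered, up to a null set, by countably many $C^1$ submanifolds. After work of Sch\"atzle \cite{Sch04,Sch09}, Menne \cite{Men13} proved that an \emph{integral} varifold of locally bounded first variation is covered by $C^2$ submanifolds, whose mean curvature is $h$. For real multiplicities, Santilli \cite{San21} obtained a $C^2$ covering when $h$ is bounded and the density is bounded away from zero. For stationary integral varifolds, stronger conclusions are now known \cite{BDF25,Ope26}. Our second theorem shows that Allard's hypothesis alone gives second order rectifiability.

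\begin{introthm}
\label{thm:B}
Let $V$ be any $k$-varifold of locally bounded first variation. Then $\wt V$-almost all points of positive upper $k$-density lie on countably many $k$-dimensional $C^2$ submanifolds. If the density of $V$ is bounded away from zero, then $h^\perp$ agrees almost everywhere with the mean curvature of these submanifolds.
\end{introthm}

The last assertion fails without the lower bound (Remark \ref{rem:example}). Real multiplicities occur naturally, for instance in the Brakke flows obtained from the parabolic Ginzburg--Landau equation \cite{BOS06}, where the density is bounded below and $h$ is only known to be square integrable.

The proof gives two further results. Theorem \ref{thm:uniform} states that, for varifolds of density at least one, the covering is uniform: outside a set of measure $\varepsilon$, the number and the curvature of the graphs are bounded in terms of $\varepsilon$, the mass, and the total first variation. To our knowledge this is new for integral varifolds as well. Theorem \ref{thm:aniso} extends the covering to hypersurfaces whose first variation with respect to a uniformly convex norm is locally bounded. The closest earlier result, due to Kolasi\'nski and Santilli \cite{KS25}, assumes bounded anisotropic mean curvature and a condition on the Hausdorff measure of the support.

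The proof is short and does not use \cite{Men13}. Its idea is as follows. Suppose that $V$ is close to a plane, with tangential coordinates $y$ and a normal coordinate $z$. Rather than approximating $V$ by a multiple-valued graph, which is where integrality enters in \cite{Men13}, we fix a number $c>0$ and solve
\[
-\Delta w(y) = \bigl(\text{mass of $V$ on the fiber over $y$ that lies above $w(y)$}\bigr) - c.
\]
The solution has bounded Laplacian however rough $V$ is. We then insert the vector field $\mathbf 1_{\{z>w\}}\nabla(z-w)$ in the first variation. As in Kato's inequality \cite{Kat72}, the singular term has a favorable sign, and the equation turns the main term into $\int\abs{\Delta w}^2$. Hence $\Delta w$ is small on most fibers, so that $w(y)$ is approximately a quantile of the mass on the fiber. Since this mass consists of atoms, $w(y)$ is \emph{exactly} the height of one of the sheets. Varying $c$ captures all sheets. The variational problem for $w$ uses the loss function of quantile regression \cite{KB78}.

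Section \ref{sec:prelim} contains the notation, the known results that we use, and the precise statements. Section \ref{sec:approx} carries out the argument just described. In Section \ref{sec:static} we prove the theorems on a single varifold, and in Section \ref{sec:flow} those on flows.

\section{Preliminaries and main results}
\label{sec:prelim}

\subsection{Basic notation}

We fix integers $1\le k<n$, an open set $U\subset\R^n$, and an open interval $I$. We write $B_r(x)$ for open balls in $\R^n$, $B_r=B_r(0)$, and $B^m_r$ for the open ball of radius $r$ about $0$ in $\R^m$. A plane $S\in\G(n,k)$ also denotes the orthogonal projection onto it. The product of matrices $A\cdot B$ is $\sum A_{il}B_{il}$, and $(\nabla X)_{il}=\partial_lX_i$.

For $T\in\G(n,k)$ and $w\colon T\to T^\perp$, we put $\graph w=\{y+w(y):y\in T\}$, and $\norm{w}_{W^{2,\infty}}$ is the sum of the $L^\infty$ norms of $w$, $\nabla w$, and $\nabla^2w$. For a function $f$ from an open subset of $T\times\R$ to $T^\perp$, $\graph f$ is the set of points $(y+f(y,t),t)$. We call $f$ \emph{classical} if $f$, $\nabla f$, $\nabla^2f$, and $\partial_tf$ exist and are continuous, where $\nabla$ acts on $y$.

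\subsection{Varifolds}

Our references are \cite{All72,Sim83}. The space $\V_k(U)$ of $k$-varifolds consists of the Radon measures on $U\times\G(n,k)$. For $V\in\V_k(U)$, $\wt V$ is its weight, $\Theta^{*k}(\wt V,x)$ is the upper $k$-density of $\wt V$, and
\[
\delta V(X)=\int S\cdot\nabla X(x)\,dV(x,S),\qquad X\in C^1_c(U;\R^n),
\]
is its first variation. If $\delta V$ is locally bounded, $\wt{\delta V}$ is its total variation, and $h=h(V,\cdot)$ is defined by requiring $\delta V+h\wt V$ to be singular with respect to $\wt V$.

A varifold is rectifiable if it is induced by a countably $k$-rectifiable set $\Sigma$ and a locally $\haus^k$-integrable density $\theta\colon\Sigma\to(0,\infty)$, and integral if $\theta$ takes integer values. In that case $S(x)$ denotes the approximate tangent plane, and $h^\perp=S(x)^\perp h$. Lower bounds on the density are understood $\wt V$-almost everywhere. The varifold of a plane $T$ with density one is $\abs T$.

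We use the following known results.

\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item\label{F:Allard} \emph{Rectifiability and compactness} \cite[5.5, 5.6]{All72}. If $\delta V$ is locally bounded, the restriction of $V$ to $\{\Theta^{*k}(\wt V,\cdot)>0\}$ is rectifiable. A sequence of rectifiable varifolds of density at least $1$, with bounded masses and total first variations, has a subsequence converging to a rectifiable varifold of density at least $1$.

\item\label{F:Sobolev} \emph{Sobolev inequality} \cite[Section 7]{All72}, \cite{MS73}, \cite[Section 10]{Men16}. If $V$ is rectifiable with density at least $\gamma>0$ and locally bounded first variation, then for $\varphi\in C^1_c(U)$,
\[
\norm{\varphi}_{L^{k/(k-1)}(\wt V)}\le C(n,\gamma)\Bigl(\int\abs{S\nabla\varphi}\,d\wt V+\int\abs\varphi\,d\wt{\delta V}\Bigr).
\]
For $k=1$ the left-hand side is the $L^\infty$ norm.

\item\label{F:constancy} \emph{Strong constancy} \cite[1.(4)]{All86}. Let $\nu_j$ be non-negative measures on $B^k_3$ of bounded mass which converge weakly to $\theta_0\leb^k$. If $\abs{\int\nabla\psi\,d\nu_j}\le\varepsilon_j\norm\psi_{C^1}$ for all $\psi\in C^1_c(B^k_3)$, with $\varepsilon_j\to0$, then $\nu_j\to\theta_0\leb^k$ in total variation on $B^k_2$.

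\item\label{F:trunc} \emph{Truncation} \cite{Liu77}, \cite[Proposition A.2]{FJM02}. Let $B\subset\R^k$ be a ball, $w\in W^{2,2}(B)$, and $\Lambda>0$. There is $w_\Lambda\colon\R^k\to\R$ with $\norm{w_\Lambda}_{W^{2,\infty}}\le\Lambda$ and
\[
\leb^k(B\cap\{w\ne w_\Lambda\})\le C(B)\Lambda^{-2}\norm w^2_{W^{2,2}(B)}.
\]

\item\label{F:ADHR} \emph{Divergence-measure fields} \cite[Theorem 1.3]{ADHR19}. Let $\mu$ be a Radon measure on an open subset of $\R^d$, and let $M\in L^1_\loc(\mu)$ be a matrix field of rank at least $\ell\ge1$ almost everywhere. If the row-wise divergence of $M\mu$ is a Radon measure $\sigma$, then $\mu$ vanishes on Borel sets of zero $\ell$-dimensional integral-geometric measure.
\end{enumerate}

To obtain \ref{F:ADHR}, apply the cited theorem to the pair $(M\mu,\sigma)$ and the operator $(\mathbf M,\sigma)\mapsto\operatorname{div}\mathbf M-\sigma$. Its $\ell$-wave cone consists of the pairs whose matrix component has rank less than $\ell$.

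\subsection{Generalized notion of velocity}

\begin{definition}
\label{def:flow}
A family $\{V_t\}_{t\in I}\subset\V_k(U)$ is a \emph{rectifiable flow with velocity $v$} if the following conditions hold.
\begin{enumerate}[label=(\roman*)]
\item The map $t\mapsto V_t$ is weakly measurable, and $V_t$ is rectifiable for a.e.\ $t$.
\item For every $\tilde U\subset\subset U$, the function $t\mapsto\wt{V_t}(\tilde U)+\wt{\delta V_t}(\tilde U)$ is locally integrable on $I$.
\item With $d\mu=d\wt{V_t}dt$, we have $v\in L^1_\loc(\mu;\R^n)$, and there is a signed Radon measure $\xi$ on $U\times I$ such that
\begin{equation}
\label{eq:xi}
\int(\partial_t\phi+\nabla\phi\cdot v)\,d\mu=\int\phi\,d\xi\qquad\text{for all }\phi\in C^1_c(U\times I).
\end{equation}
\end{enumerate}
\end{definition}

This includes the $L^2$-flows of \cite{MR08}. It also includes every rectifiable family for which $\wt{\delta V_t}\ll\wt{V_t}$ for a.e.\ $t$, $h,v\in L^2_\loc(\mu)$, and \eqref{eq:Brakke} holds. Indeed, as noted in \cite{Mot25}, the right-hand side of \eqref{eq:Brakke}, taken over all of $I$, is then a non-negative distribution and hence a measure, while $h\cdot v\in L^1_\loc(\mu)$.

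\subsection{Main results}

We begin with flows.

\begin{theorem}
\label{thm:flow}
Let $\{V_t\}_{t\in I}$ be a rectifiable flow with velocity $v$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item There are countably many planes $T_i\in\G(n,k)$ and classical functions $f_i\colon T_i\times\R\to T_i^\perp$ whose graphs cover $\mu$-almost all of $U\times I$.
\item If $f\colon T\times\R\to T^\perp$ is classical, then at $\mu$-a.e.\ point $(y+f(y,t),t)$ of its graph,
\begin{equation}
\label{eq:velocity}
\partial_tf=T^\perp v-\nabla_{Tv}f.
\end{equation}
\item Suppose that, for a.e.\ $t$, the density of $V_t$ is locally bounded away from zero. If $f$ is as in \textup{(2)}, then for a.e.\ $t$, $h(V_t,\cdot)^\perp$ is the mean curvature vector of $\graph f(\cdot,t)$ at $\wt{V_t}$-a.e.\ point of that graph.
\end{enumerate}
\end{theorem}

Identity \eqref{eq:velocity} is the one proved in \cite{Mot25} for a single graph, and it says that $v^\perp$ is the normal velocity of $\graph f(\cdot,t)$. In particular, $v^\perp$ is uniquely determined by $\{V_t\}$.

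\begin{corollary}
\label{cor:forcing}
Let $\{V_t\}_{t\in I}$ be a Brakke flow with forcing term $u$, with $h,u\in L^2_\loc(\mu;\R^n)$. Suppose that for a.e.\ $t$ the varifold $V_t$ is integral, or more generally rectifiable with density locally bounded away from zero. Then $\mu$-almost all of $U\times I$ is covered by the graphs of countably many classical functions $f\colon T\times\R\to T^\perp$, each of which satisfies
\[
\partial_tf=\sum_{i,l=1}^kg^{il}\partial_{il}f+T^\perp u-\nabla_{Tu}f,\qquad(g^{il})=(\delta_{il}+\partial_if\cdot\partial_lf)^{-1},
\]
at $\mu$-a.e.\ point of its graph.
\end{corollary}

The next three theorems concern a single varifold.

\begin{theorem}
\label{thm:static}
Let $V\in\V_k(U)$ have locally bounded first variation.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Countably many $k$-dimensional $C^2$ submanifolds cover $\wt V$-almost all of the set $\{\Theta^{*k}(\wt V,\cdot)>0\}$.
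\item Suppose that $V$ is rectifiable with density locally bounded away from zero. If $M$ is a $k$-dimensional $C^2$ submanifold with mean curvature vector $H_M$, then $h(V,\cdot)^\perp=H_M$ at $\wt V$-a.e.\ point of $M$.
\end{enumerate}
\end{theorem}

For integral varifolds $h=h^\perp$ by \cite[5.8]{Bra78}, so Theorem \ref{thm:static} contains the second order rectifiability theorem of \cite{Men13}.

\begin{theorem}
\label{thm:uniform}
For all $E,\varepsilon>0$ there is $L=L(n,k,E,\varepsilon)$ with the following property. If $V\in\V_k(B_2)$ is rectifiable with density at least $1$ and $\wt V(B_2)+\wt{\delta V}(B_2)\le E$, then there are at most $L$ functions $w_i\colon T_i\to T_i^\perp$, $T_i\in\G(n,k)$, such that
\[
\norm{w_i}_{W^{2,\infty}}\le L\qquad\text{and}\qquad\wt V\Bigl(B_1\setminus\bigcup_i\graph w_i\Bigr)\le\varepsilon.
\]
\end{theorem}

\begin{remark}
Theorem \ref{thm:static} defines a second fundamental form $A$ of $V$ almost everywhere, and Theorem \ref{thm:uniform} gives $\wt V(B_1\cap\{\abs A>C(n)L\})\le\varepsilon$. The $L^2$ estimate that holds for graphs \cite{Mot25} has no analogue here: rescalings of Scherk's singly periodic surface have $h=0$ and bounded area in $B_2$, while $\int_{B_1}\abs A^2$ is unbounded. Our proof gives no explicit dependence of $L$ on $\varepsilon$.
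\end{remark}

Now let $k=n-1$, and let $F$ be a norm on $\R^n$ of class $C^3$ away from $0$ such that $\nabla^2F(\nu)$ is positive definite on $\nu^\perp$ for every $\nu\ne0$. With $\nu$ a unit normal of $S$, the first variation of $\int F(\nu)\,dV$ is
\[
\delta_FV(X)=\int B_F(\nu)\cdot\nabla X\,dV,\qquad B_F(\nu)=F(\nu)\,\id-\nu\otimes\nabla F(\nu).
\]

\begin{theorem}
\label{thm:aniso}
If $V\in\V_{n-1}(U)$ is rectifiable and $\delta_FV$ is locally bounded, then countably many $C^2$ hypersurfaces cover $\wt V$-almost all of $U$.
\end{theorem}

\section{Approximation by graphs with bounded Hessian}
\label{sec:approx}

In this section $x=(y,z)\in\R^k\times\R^{n-k}$, $T=\R^k\times\{0\}$, and $D_r=B^k_r\times B^{n-k}_r$. The following proposition is a second order counterpart of the Lipschitz approximation in \cite[5.4]{Bra78}.

\begin{proposition}
\label{prop:approx}
Let $\theta_0,\gamma>0$, and let $V_j=W_j+R_j$, where $W_j,R_j\in\V_k(D_4)$ and $W_j$ is rectifiable with density at least $\gamma$. Suppose that
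\[
V_j\to\theta_0\abs T\quad\text{as varifolds in }D_4,\qquad\wt{R_j}(D_4)+\wt{\delta V_j}(D_4)\to0.
\]
Then there are families $\mathcal W_j$, each consisting of at most $(4\theta_0/\gamma)^{n-k}$ functions $w\colon\R^k\to\R^{n-k}$ with $\norm w_{W^{2,\infty}}\le1$, such that
\[
\wt{V_j}\Bigl(D_1\setminus\bigcup_{w\in\mathcal W_j}\graph w\Bigr)\to0.
\]
\end{proposition}

\begin{proof}
Constants $C$ depend only on $n$, $\theta_0$, and $\gamma$. Fix cut-off functions $\chi\in C^\infty_c(B^{n-k}_2)$ and $\phi\in C^\infty_c(B^k_2)$ with values in $[0,1]$, such that $\chi=1$ on $B^{n-k}_1$ and $\phi=1$ on $B^k_{3/2}$.

\smallskip\noindent\emph{Step 1: the measures on the fibers.}
By the convergence of $V_j$,
\[
\eta_j':=\wt{\delta V_j}(D_4)+\int_{D_3\times\G(n,k)}(\abs z+\abs{S-T})\,dV_j\to0.
\]
Let $\lambda_j$ be the restriction of $\chi(z)\wt{V_j}$ to $D_3$, and let $\nu_j$ be its image under $T$. For $\psi\in C^1_c(B^k_3)$ and $i\le k$, the field $X=\psi(y)\chi(z)e_i$ satisfies $T\cdot\nabla X=\chi\,\partial_i\psi$. Hence
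\begin{equation}
\label{eq:constancy}
\Bigl|\int\partial_i\psi\,d\nu_j\Bigr|=\Bigl|\delta V_j(X)+\int(T-S)\cdot\nabla X\,dV_j\Bigr|\le C\eta_j'\norm\psi_{C^1},
\end{equation}
and \ref{F:constancy} shows that $\nu_j\to\theta_0\leb^k$ in total variation on $B^k_2$.

Let $\Sigma_j$ and $\theta_j\geq\gamma$ be the set and the density of $W_j$, and let $J\in[0,1]$ be the Jacobian of $T$ on the tangent planes of $\Sigma_j$. Where $J=0$ we have $\abs{S-T}\ge1$, so this part of $\Sigma_j\cap D_3$ has measure at most $\eta_j'$. By the area formula, the restriction of $\chi\wt{W_j}$ to $\{J>0,\ \abs y<2\}$ equals $dm_{j,y}(z)\,dy$, where
\[
m_{j,y}=\sum_{(y,z)\in\Sigma_j,\ J(y,z)>0}\frac{\chi(z)\theta_j(y,z)}{J(y,z)}\,\delta_z .
\]
It follows that the total mass of $m_{j,y}$ converges to $\theta_0$ in $L^1(B^k_2)$ as a function of $y$.

We replace $m_{j,y}$ by $0$ whenever its mass exceeds $\theta_0+\gamma/4$. After this change, let $\rho_j(y)$ be the mass of $m_{j,y}$ and put $d\lambda_j'=dm_{j,y}(z)\,dy$. Then $\lambda_j'\le\lambda_j$ and $\rho_j\le\theta_0+\gamma/4$, and there are positive numbers $\eta_j\to0$ with
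\begin{equation}
\label{eq:eta}
\eta_j'+(\lambda_j-\lambda_j')(\{\abs y<2\})+\norm{\rho_j-\theta_0}_{L^2(B^k_2)}\le\eta_j.
\end{equation}
On $B^{n-k}_1$, the measure $m_{j,y}$ is a sum of atoms of mass at least $\gamma$. We may assume $\eta_j\le1$. From now on we write $m_y$ for $m_{j,y}$.

\smallskip\noindent\emph{Step 2: a Kato inequality.}
Fix $a\in\{1,\dots,n-k\}$. Let $\Lambda\ge1$, let $w\colon\R^k\to\R$ satisfy $\norm w_{W^{2,\infty}}\le\Lambda$, and let $\Psi\in C^1(\R;[0,1])$ be non-decreasing. We claim that
\begin{equation}
\label{eq:Kato}
-\int\phi\,\Psi(z_a-w(y))\,\Delta w(y)\,d\lambda_j'\le C\int_{B^k_2}\abs{\nabla w}\,dy+C\Lambda\eta_j,
\end{equation}
with $C$ independent of $\Psi$.

The projection of $\lambda_j'$ has bounded density, so by mollification and dominated convergence we may assume that $w$ is smooth. Put $g=z_a-w(y)$ and $X=\phi\chi\Psi(g)\nabla g$. Then $\abs X\le C\Lambda$ and
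\begin{equation}
\label{eq:div}
S\cdot\nabla X=\phi\chi\Psi'(g)\abs{S\nabla g}^2+\phi\chi\Psi(g)\,S\cdot\nabla^2g+\Psi(g)\nabla(\phi\chi)\cdot S\nabla g.
\end{equation}
The first term is non-negative. In the other two we replace $S$ by $T$, and use $T\cdot\nabla^2g=-\Delta w$ and $\nabla(\phi\chi)\cdot T\nabla g=-\chi\nabla\phi\cdot\nabla w$. On $D_2$, which contains the support of $X$, this gives
\[
S\cdot\nabla X\ge-\phi\chi\Psi(g)\Delta w-C\chi\abs{\nabla w}-C\Lambda\abs{S-T}.
\]
We integrate with respect to $V_j$ and use $\delta V_j(X)\le C\Lambda\eta_j$. By \eqref{eq:eta}, replacing $\lambda_j$ by $\lambda_j'$ costs at most $C\Lambda\eta_j$. Since $\rho_j\le C$, we obtain \eqref{eq:Kato}.

\smallskip\noindent\emph{Step 3: the comparison function.}
Fix $c\in(0,\theta_0]$ and $\sigma\in(0,1)$. Choose a non-decreasing $C^1$ function $\Psi_\sigma$ with $\Psi_\sigma=0$ on $(-\infty,0]$ and $\Psi_\sigma=1$ on $[\sigma,\infty)$, and let $\Phi_\sigma$ be a primitive of it. The functional
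\[
\int_{B^k_2}\Bigl(\frac12\abs{\nabla w}^2+cw\Bigr)\,dy+\int\Phi_\sigma(z_a-w(y))\,d\lambda_j'
\]
is convex, continuous, and coercive on $W^{1,2}_0(B^k_2)$. Its minimizer $w=w^\sigma$ solves
\begin{equation}
\label{eq:EL}
-\Delta w=q-c,\qquad q(y):=\int\Psi_\sigma(z_a-w(y))\,dm_y(z)\in[0,\rho_j(y)].
\end{equation}
In particular, $\abs{\Delta w}\le C$ and $\norm w_{W^{2,2}(B^k_2)}\le C$.

We next show that $\nabla w$ is small. If $w(y)\ge0$, then $\Psi_\sigma(z_a-w(y))>0$ implies $w(y)\le\abs z$. Hence $(q-c)w\le\int\abs z\,dm_y$. If $w(y)<0$, then $\Psi_\sigma(z_a-w(y))<1$ implies $\abs{w(y)}\le\abs z+\sigma$. Hence
\[
(q-c)w\le(\theta_0-\rho_j)\abs w+(\rho_j-q)\abs w\le\abs{\theta_0-\rho_j}\abs w+\int(\abs z+\sigma)\,dm_y.
\]
Multiplying \eqref{eq:EL} by $w$ and using \eqref{eq:eta}, we find
\begin{equation}
\label{eq:grad}
\int_{B^k_2}\abs{\nabla w}^2\,dy\le C(\eta_j+\sigma).
\end{equation}

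\smallskip\noindent\emph{Step 4: the Laplacian of $w$ is small.}
Let $w_\Lambda$ be the truncation of $w$ given by \ref{F:trunc}. The set $Z=B^k_2\cap\{w\ne w_\Lambda\}$ has measure at most $C\Lambda^{-2}$, and the first and second derivatives of $w$ and $w_\Lambda$ agree almost everywhere outside $Z$. We apply \eqref{eq:Kato} to $w_\Lambda$ and $\Psi_\sigma$. On $Z$ all integrands, after integration over the fibers, are bounded by $C\Lambda$. Therefore
\begin{equation}
\label{eq:after}
-\int\phi\,q\,\Delta w\,dy\le C\int_{B^k_2}\abs{\nabla w}\,dy+C\Lambda^{-1}+C\Lambda\eta_j.
\end{equation}
Since $q=c-\Delta w$, the left-hand side equals
\[
\int\phi\abs{\Delta w}^2\,dy+c\int\nabla\phi\cdot\nabla w\,dy.
\]
Choosing $\Lambda=\eta_j^{-1/2}$ and using \eqref{eq:grad}, we obtain $\int\phi\abs{\Delta w}^2\,dy\le C(\eta_j+\sigma)^{1/2}$. The interior $W^{2,2}$ estimate, the Poincar\'e inequality, and \eqref{eq:grad} then yield
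\[
\norm{w^\sigma}^2_{W^{2,2}(B^k_1)}\le C(\eta_j+\sigma)^{1/2}.
\]

Now let $\sigma\to0$ with $j$ fixed. Along a subsequence, $w^\sigma$ converges weakly in $W^{2,2}(B^k_2)$ and almost everywhere to a function $w^{a,c}$, and
\begin{equation}
\label{eq:small}
\norm{w^{a,c}}^2_{W^{2,2}(B^k_1)}\le C\eta_j^{1/2}.
\end{equation}
At a point $y$ of convergence, $\Psi_\sigma(z_a-w^\sigma(y))$ tends to $1$ if $z_a>w^{a,c}(y)$ and to $0$ if $z_a<w^{a,c}(y)$. By \eqref{eq:EL} and Fatou's lemma, for a.e.\ $y\in B^k_2$,
\begin{equation}
\label{eq:quantile}
m_y(\{z_a>w^{a,c}(y)\})\le c-\Delta w^{a,c}(y)\le m_y(\{z_a\ge w^{a,c}(y)\}).
\end{equation}

\smallskip\noindent\emph{Step 5: the graphs contain the atoms.}
Let $\mathcal C$ be the set of integer multiples of $\gamma/4$ in $(0,\theta_0]$. For each $a$ and each $c\in\mathcal C$, let $\bar w^{a,c}$ be the truncation of $w^{a,c}|_{B^k_1}$ at level $1/n$. By \eqref{eq:small} and \ref{F:trunc}, there is a set $Y_j\subset B^k_1$ of measure at most $C\eta_j^{1/2}$ such that, for $y\in B^k_1\setminus Y_j$ and all $a$ and $c\in\mathcal C$, \eqref{eq:quantile} holds and
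\[
\abs{\Delta w^{a,c}(y)}<\gamma/4,\qquad w^{a,c}(y)=\bar w^{a,c}(y).
\]

Take such a $y$, an atom $z^0\in B^{n-k}_1$ of $m_y$, and an index $a$. The numbers
\[
\alpha=m_y(\{z_a>z^0_a\}),\qquad\beta=m_y(\{z_a\ge z^0_a\})
\]
satisfy $0\le\alpha\le\beta-\gamma$ and $\beta\le\theta_0+\gamma/4$. Hence there is $c\in\mathcal C$ with $\alpha+\gamma/4\le c\le\beta-\gamma/4$, and so
\[
\alpha<c-\Delta w^{a,c}(y)<\beta.
\]
If $w^{a,c}(y)>z^0_a$, the right-hand side of \eqref{eq:quantile} is at most $\alpha$. If $w^{a,c}(y)<z^0_a$, its left-hand side is at least $\beta$. Both are impossible, so $\bar w^{a,c}(y)=z^0_a$.

Let $\mathcal W_j$ consist of the functions $(\bar w^{1,c_1},\dots,\bar w^{n-k,c_{n-k}})$ with $c_1,\dots,c_{n-k}\in\mathcal C$. We have shown that their graphs cover $\lambda_j'$-almost all of $D_1\cap\{y\notin Y_j\}$. By \eqref{eq:eta}, the part of $D_1$ left uncovered has $\wt{V_j}$ measure at most $\eta_j+C\leb^k(Y_j)$, which tends to $0$.
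\end{proof}

\section{Proofs of Theorems \ref{thm:static}, \ref{thm:uniform}, and \ref{thm:aniso}}
\label{sec:static}

For $V\in\V_k(U)$, let $V^{x_0,r}$ be its image under $x\mapsto(x-x_0)/r$. Thus
\[
\wt{V^{x_0,r}}(B_s)=r^{-k}\wt V(B_{rs}(x_0)),\qquad\wt{\delta V^{x_0,r}}(B_s)=r^{1-k}\wt{\delta V}(B_{rs}(x_0)).
\]

\subsection{The covering}

\begin{proof}[Proof of Theorem \ref{thm:static}\,(1)]
Let $W$ be the restriction of $V$ to $\{\Theta^{*k}(\wt V,\cdot)>0\}$. It is rectifiable by \ref{F:Allard}; let $\theta$ be its density. Fix $\tilde U\subset\subset U$, and choose a countable union $Z$ of $k$-dimensional $C^2$ submanifolds which maximizes $\wt W(Z\cap\tilde U)$. Then $\tilde U\setminus Z$ meets each such submanifold in a $\wt W$-null set. The same is true for the graph of a $W^{2,\infty}$ function, because $\haus^k$-almost all of it is covered by countably many $C^2$ graphs \cite[3.1.15]{Fed69}.

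Suppose that $\wt W(\tilde U\setminus Z)>0$. By the differentiation theorem for Radon measures, there is $x_0\in\tilde U\setminus Z$ at which $W$ has a tangent plane $T$ with multiplicity $\theta_0\in(0,\infty)$, and
\begin{gather*}
\wt{\delta V}(B_r(x_0))=O(r^k),\qquad\wt{V-W}(B_r(x_0))=o(r^k),\\
\wt W\bigl(B_r(x_0)\cap(Z\cup\{\theta<\theta_0/2\})\bigr)=o(r^k).
\end{gather*}
After a rotation, Proposition \ref{prop:approx} applies to $V^{x_0,r_j}$ for any $r_j\to0$, with $\gamma=\theta_0/2$ and with $W_j$ the rescaled restriction of $W$ to $\{\theta\ge\gamma\}$. Thus finitely many $W^{2,\infty}$ graphs cover $B_{r_j}(x_0)$ up to measure $o(r_j^k)$. It follows that $\wt W(B_{r_j}(x_0)\setminus Z)=o(r_j^k)$, and hence that $\wt W(B_{r_j}(x_0))=o(r_j^k)$. This contradicts $\theta_0>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Suppose that, for some $E$ and $\varepsilon$, the conclusion with $L=j$ fails for a varifold $V_j$ satisfying the hypotheses. By \ref{F:Allard}, we may assume that $V_j\to V$, where $V$ is rectifiable, and that $\wt{\delta V_j}$ converges weakly to a Radon measure $\omega$. At $\wt V$-a.e.\ $x_0$, $V$ has a tangent plane $T$ with multiplicity $\theta_0\in(0,\infty)$, and $\omega(\overline B_r(x_0))=O(r^k)$.

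We claim that, for such an $x_0$ and each sufficiently small $r$, the following holds for all large $j$. There are at most $(4\theta_0)^{n-k}$ functions with $W^{2,\infty}$ norm at most $C(n)/r$ whose graphs cover $\overline B_r(x_0)$ up to $\wt{V_j}$ measure $\varepsilon(2E)^{-1}\wt V(B_r(x_0))$.

Otherwise there are radii $r_i\to0$, for each of which this fails for infinitely many $j$. Among these we choose $j_i$ so large that $V_{j_i}^{x_0,2r_i}\to\theta_0\abs T$ and $\wt{\delta V_{j_i}^{x_0,2r_i}}(B_8)\to0$. Proposition \ref{prop:approx}, with $\gamma=1$ and $R_j=0$, then provides graphs that leave a measure $o(r_i^k)$ uncovered. This is a contradiction, and the claim follows.

By the Besicovitch covering theorem, there are finitely many disjoint closed balls in $B_2$ as in the claim, with $\wt V$-null boundaries, such that the compact set $K$ obtained by removing their interiors from $\overline B_1$ has $\wt V(K)<\varepsilon/2$. Then $\wt{V_j}(K)<\varepsilon/2$ for large $j$. The graphs associated with these balls cover $B_1$ up to $\wt{V_j}$ measure $\varepsilon$, and their number and their norms are bounded independently of $j$. This contradicts the choice of $V_j$.
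\end{proof}

\subsection{The mean curvature}

The next lemma combines \eqref{eq:div} with a weight used by Boccardo and Gallou\"et \cite{BG89} for equations with measure data.

\begin{lemma}
\label{lem:decay}
Let $V$ be as in Theorem \ref{thm:static}\,\textup{(2)}, and let $g\in C^2(U)$. For $\wt V$-a.e.\ $x_0\in\{g=0\}$,
\[
e(r):=r^{-k-1}\int_{B_r(x_0)}\bigl(r^{-1}\abs g+\abs{S\nabla g}\bigr)\,d\wt V\to0\qquad\text{as }r\to0.
\]
\end{lemma}

\begin{proof}
Put $V_r=V^{x_0,r}$ and $g_r(x)=g(x_0+rx)/r$. For almost every $x_0\in\{g=0\}$ and all small $r$,
\[
\wt{V_r}(B_2)\le C,\qquad\wt{\delta V_r}(B_2)\le Cr,\qquad\eta(r):=\wt{V_r}(B_1\cap\{g_r\ne0\})\to0.
\]
Here and below $C$ is independent of $r$. On $B_2$ we also have $\abs{g_r}+\abs{\nabla g_r}\le C$ and $\abs{\nabla^2g_r}\le Cr$. With $\kappa:=r(1+e(2r))$,
\[
\int_{B_2}(\abs{g_r}+\abs{S\nabla g_r})\,d\wt{V_r}\le C\kappa.
\]

Take $\phi\in C^1_c(B_2;[0,1])$ with $\phi=1$ on $B_1$. By \ref{F:Sobolev} applied to $\phi g_r$, the $L^{k/(k-1)}$ norm of $g_r$ on $B_1$ is at most $C\kappa$. For $p=1+1/k$ and $r$ so small that $\eta(r)\le1$, H\"older's inequality gives
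\begin{equation}
\label{eq:Holder}
\int_{B_1}\abs{g_r}\,d\wt{V_r}\le C\kappa\,\eta(r)^{1/k},\qquad\int_{B_1\cap\{g_r\ne0\}}\Bigl(1+\frac{\abs{g_r}}\kappa\Bigr)^p\,d\wt{V_r}\le C\eta(r)^{1/k^2}.
\end{equation}

Define $\Psi$ by $\Psi(0)=0$ and $\Psi'(s)=\kappa^{-1}(1+\abs s/\kappa)^{-p}$, so that $\abs\Psi\le k$. Inserting $X=\phi\Psi(g_r)\nabla g_r$ in $\delta V_r$ and computing as in \eqref{eq:div}, we obtain
\[
\int_{B_1}\Psi'(g_r)\abs{S\nabla g_r}^2\,d\wt{V_r}\le C\kappa.
\]
Since $V$ is rectifiable, $S\nabla g_r=0$ almost everywhere on $\{g_r=0\}$. The Cauchy--Schwarz inequality and \eqref{eq:Holder} therefore give
\[
\int_{B_1}\abs{S\nabla g_r}\,d\wt{V_r}\le C\kappa\,\eta(r)^{1/(2k^2)}.
\]
Altogether,
\[
e(r)\le C\eta(r)^{1/(2k^2)}(1+e(2r)).
\]
Choose a small $r_0$ such that the coefficient is at most $1/2$ for $r\le r_0$. As $e$ is bounded on $[r_0,2r_0]$, iteration shows that it is bounded on $(0,2r_0]$. The same inequality now implies $e(r)\to0$.
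\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:static}\,(2)]
The assertion is local, so we may assume that $M$ is the common zero set of $n-k$ functions of class $C^2$ with linearly independent gradients. Let $g$ be one of them. Fix a non-negative $\phi\in C^1_c(B_1)$ with $\phi(0)>0$, and put $\phi_r(x)=\phi((x-x_0)/r)$. Then
\[
\int\phi_r\,S\cdot\nabla^2g\,d\wt V+\int\nabla\phi_r\cdot S\nabla g\,d\wt V=\delta V(\phi_r\nabla g).
\]
We divide by $\int\phi_r\,d\wt V$, which is comparable to $r^k$, and let $r\to0$. By Lemma \ref{lem:decay} and the differentiation theorem,
\[
S\cdot\nabla^2g=-h\cdot\nabla g\qquad\text{at $\wt V$-a.e.\ }x_0\in M.
\]
On the other hand, $S(x_0)=T_{x_0}M$ at almost every such point, and $T_{x_0}M\cdot\nabla^2g+H_M\cdot\nabla g=\Delta_Mg=0$. Hence $(h-H_M)\cdot\nabla g=0$. The gradients of the $n-k$ functions span the normal space, so $h^\perp=H_M$.
\end{proof}

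\begin{remark}
\label{rem:example}
The lower density bound in Theorem \ref{thm:static}\,(2) cannot be omitted. Let $n=2$ and $k=1$. Choose a locally finite subset $P$ of $\R^2\setminus\overline B_1$ such that $\dist(x,P)\le(\abs x-1)/2$ for $\abs x>1$. The function
\[
\psi(x)=\max\Bigl\{0,\ \sup_{p\in P}\bigl(2p\cdot x-\abs p^2-1\bigr)\Bigr\}=\max\bigl\{0,\ \abs x^2-1-\dist(x,P)^2\bigr\}
\]
is convex. It vanishes on $\overline B_1$, and outside $\overline B_1$ its gradient equals $2p$ on the Voronoi cell of $p$. The exterior trace of $\nabla\psi$ on $\partial B_1$ is $2x$. Hence $\nabla^2\psi=\theta\,\nu\otimes\nu\,\haus^1$ on the union $\Sigma$ of $\partial B_1$ and the exterior Voronoi edges, and $\nabla^2\psi$ vanishes elsewhere. Here $\nu$ is the unit normal of $\Sigma$, $\theta>0$, and $\theta=2$ on $\partial B_1$.

The cofactor matrix of a Hessian is divergence free. Therefore $\Sigma$ and $\theta$ define a \emph{stationary} rectifiable varifold which contains the unit circle with density $2$. The corresponding static flow shows that the lower bound is also needed in Theorem \ref{thm:flow}\,(3) and Corollary \ref{cor:forcing}.
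\end{remark}

\subsection{Anisotropic hypersurfaces}

The vector field used below is familiar from the anisotropic maximum principle \cite{SW89}.

\begin{proof}[Proof of Theorem \ref{thm:aniso}]
It suffices to prove Proposition \ref{prop:approx} with $\delta_F$ in place of $\delta$, with constants depending also on $F$. The proof of Theorem \ref{thm:static}\,(1) then applies with $W=V$, since rotations preserve the assumptions on $F$. The first variation enters the proof of the proposition only in \eqref{eq:constancy} and \eqref{eq:Kato}.

The matrix $B_F(\nu)$ is a Lipschitz function of the plane $S=\nu^\perp$. For $X=\psi(y)\chi(z)e_i$ with $i\le k$, we have $B_F(e_n)\cdot\nabla X=F(e_n)\chi\,\partial_i\psi$. Thus the bound in \eqref{eq:constancy} remains valid.

In Step 2, we take $g=z-w(y)$ and $X=\phi\chi\Psi(g)\nabla F(\nabla g)$. With $p=\nabla g$, the coefficient of $\phi\chi\Psi'(g)$ in $B_F(\nu)\cdot\nabla X$ is
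\[
B_F(\nu)\cdot(\nabla F(p)\otimes p)=F(\nu)F(p)-(\nu\cdot\nabla F(p))(p\cdot\nabla F(\nu))\ge0,
\]
because $\abs{b\cdot\nabla F(p)}\le F(b)$ for all $b$ and all $p\ne0$.

In the remaining terms we replace $\nu$ by $e_n$, and we replace $\nabla g$ by $e_n$ in the arguments of $\nabla F$ and $\nabla^2F$. These two functions are bounded and Lipschitz on $\{p_n=1\}$. Since $e_n\cdot\nabla F(e_n)=F(e_n)$ and $\nabla^2F(e_n)e_n=0$, we have
\begin{gather*}
B_F(e_n)\cdot\bigl(\nabla F(e_n)\otimes\nabla(\phi\chi)\bigr)=0,\qquad B_F(e_n)\cdot\bigl(\nabla^2F(e_n)\nabla^2g\bigr)=-\mathcal Aw,\\
\text{where}\quad\mathcal Aw:=F(e_n)\sum_{i,l\le k}\partial_{il}F(e_n)\,\partial_{il}w.
\end{gather*}
Using also $\abs{\nabla(\phi\chi)}\le C(\chi+\abs z)$, we find on $D_2$ that
\[
B_F(\nu)\cdot\nabla X\ge-\phi\chi\Psi(g)\mathcal Aw-C\chi\min\{1,\abs{\nabla w}\}(1+\abs{\nabla^2w})-C\Lambda(\abs{S-T}+\abs z).
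\]
Hence \eqref{eq:Kato} holds with $\mathcal A$ in place of $\Delta$, and with $\min\{1,\abs{\nabla w}\}(1+\abs{\nabla^2w})$ in place of $\abs{\nabla w}$.

The operator $\mathcal A$ is elliptic with constant coefficients. We carry out Steps 3--5 with $\mathcal A$ and its Dirichlet form. The only other change is in the first integral on the right-hand side of \eqref{eq:after}. The new integrand is still at most $C\Lambda$ on $Z$, and its integral over the complement of $Z$ is at most $C\norm{\nabla w}_{L^2}$, because $\norm w_{W^{2,2}}\le C$. This is the bound used in Step 4.
\end{proof}

\section{Second order structure of flows}
\label{sec:flow}

Throughout this section $\{V_t\}_{t\in I}$ is a rectifiable flow with velocity $v$. We write $S(x,t)$ for the tangent plane of $V_t$. It is $\mu$-measurable, being the density with respect to $\mu$ of the matrix-valued measure $\phi\mapsto\int_I\int\phi(x,t)S\,dV_t\,dt$.

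We first show that the tangent planes considered in \cite{MR08} exist almost everywhere.

\begin{lemma}
\label{lem:rect}
There are a countably $(k+1)$-rectifiable set $R\subset U\times I$ and a positive function $\vartheta$ such that $\mu=\vartheta\haus^{k+1}|_R$. At $\mu$-a.e.\ point, the approximate tangent plane of $R$ is spanned by $S\times\{0\}$ and $(v,1)$.
\end{lemma}

\begin{proof}
By \eqref{eq:xi}, for each $\varphi\in C^1_c(U)$ the function $t\mapsto\wt{V_t}(\varphi)$ agrees almost everywhere with a function of locally bounded variation. Using a countable dense set of such $\varphi$, we find a set $I'\subset I$ of full measure such that, for all $t_1<t_2$ in $I'$ and all $\varphi\in C^1_c(U)$,
\begin{equation}
\label{eq:BV}
\abs[\big]{\wt{V_{t_2}}(\varphi)-\wt{V_{t_1}}(\varphi)}\le\int_{U\times[t_1,t_2]}\abs{\nabla\varphi}\abs v\,d\mu+\int_{U\times[t_1,t_2]}\abs\varphi\,d\abs\xi.
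\end{equation}

Let $\mathbf B_r$ be the closed Euclidean ball in $\R^{n+1}$ of radius $r$ about $(x_0,t_0)$. For $\mu$-a.e.\ $(x_0,t_0)$ we have $t_0\in I'$, and there are $c,C>0$ such that, for small $r$,
\[
\wt{V_{t_0}}(B_{r/4}(x_0))\ge cr^k,\qquad\int_{\mathbf B_r}\abs v\,d\mu+\abs\xi(\mathbf B_r)\le C\mu(\mathbf B_r).
\]
Take $\varphi\in C^1_c(B_{r/2}(x_0);[0,1])$ with $\varphi=1$ on $B_{r/4}(x_0)$ and $\abs{\nabla\varphi}\le8/r$. By \eqref{eq:BV},
\[
\wt{V_t}(\varphi)\ge cr^k-Cr^{-1}\mu(\mathbf B_r)\qquad\text{for a.e.\ }t\in(t_0-r/2,t_0+r/2).
\]
Integration in $t$ gives $(1+C)\mu(\mathbf B_r)\ge cr^{k+1}$. Thus $\mu$ has positive lower $(k+1)$-density almost everywhere, and so it is concentrated on a Borel set of $\sigma$-finite $\haus^{k+1}$ measure.

Now consider the $(n+1)\times(n+1)$ matrix field
\[
M=\begin{pmatrix}S&0\\v^{\mathsf T}&1\end{pmatrix},
\]
which has rank $k+1$. By (ii) and (iii) of Definition \ref{def:flow}, the row-wise divergence of $M\mu$ is a Radon measure $\sigma$. Hence \ref{F:ADHR} applies with $\ell=k+1$. Sets of zero $\haus^{k+1}$ measure have zero integral-geometric measure. By the Besicovitch--Federer theorem \cite[Chapter 18]{Mat95}, so do purely unrectifiable Borel sets of finite $\haus^{k+1}$ measure. This proves the first assertion.

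At $\mu$-a.e.\ point, $\mu$ has a tangent plane $\Pi$, $M$ has a Lebesgue point, and $\abs\sigma(\mathbf B_r)=O(r^{k+1})$. Blowing up there, we see that $M(x_0,t_0)\haus^{k+1}|_\Pi$ is divergence free. Hence the rows of $M(x_0,t_0)$ lie in $\Pi$, and they span it because the rank is $k+1$.
\end{proof}

The second lemma is a parabolic form of the Lusin--Whitney argument.

\begin{lemma}
\label{lem:Whitney}
Let $O\subset\R^k\times\R$ be bounded and open, let $f\in C^1(O;\R^{n-k})$, and let $E\subset O$ be measurable. Suppose that, for a.e.\ $t$, almost all of $E_t=\{y:(y,t)\in E\}$ is covered by countably many sets on each of which $f(\cdot,t)$ agrees with a $C^2$ function. Then for each $\varepsilon>0$ there is a classical function $\tilde f$ on $\R^k\times\R$ with $\leb^{k+1}(E\cap\{f\ne\tilde f\})<\varepsilon$.
\end{lemma}

\begin{proof}
Let $d((y,t),(y',t'))=\max\{\abs{y-y'},\abs{t-t'}^{1/2}\}$, and let $P_r(X)$ be the open balls of this metric. Let $b$ be the array of approximate partial derivatives of $\nabla f$ in the $y$ variables. It is a measurable function on a measurable set \cite[3.1.4]{Fed69}. For $X=(y,t)$ in that set, put
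\[
p_X(y',t')=f(X)+\nabla f(X)(y'-y)+\tfrac12b(X)(y'-y,y'-y)+\partial_tf(X)(t'-t).
\]

For a.e.\ $t$ and a.e.\ $y\in E_t$, there is a $C^2$ function $w$ such that $\{f(\cdot,t)=w\}$ contains $y$ and has density one at $y$, and such that $\nabla f(X)=\nabla w(y)$ and $b(X)=\nabla^2w(y)$. If $(y',t')\in P_r(X)$ and $f(y',t)=w(y')$, the continuity of $\partial_tf$ gives
\[
f(y',t')=w(y')+\partial_tf(X)(t'-t)+o(r^2)=p_X(y',t')+o(r^2).
\]
By Fubini's theorem, for a.e.\ $X\in E$,
\[
r^{-k-2}\int_{P_r(X)}\min\{1,r^{-2}\abs{f-p_X}\}\,d\leb^{k+1}\to0\qquad\text{as }r\to0.
\]
By Egorov's theorem, applied along dyadic radii, this convergence is uniform on a compact set $K\subset E$ with $\leb^{k+1}(E\setminus K)<\varepsilon$.

If $X,Y\in K$ and $d(X,Y)\le r$, then $P_r(X)\subset P_{2r}(Y)$. Thus $r^{-2}(p_X-p_Y)$ is small in measure on $P_r(X)$. For polynomials of bounded degree, convergence in measure implies convergence of the coefficients. After rescaling we obtain, uniformly in $X$ and $Y$,
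\begin{equation}
\label{eq:Whitney}
\sup_{P_r(X)}\abs{\nabla^l\partial_t^m(p_X-p_Y)}=o(r^{2-l-2m})\qquad\text{for }l+2m\le2.
\end{equation}

We now use Whitney's construction \cite[Chapter VI]{Ste70} with the metric $d$. Decompose the complement of $K$ into parabolic dyadic cubes $Q$ whose diameters $r_Q$ are comparable to their distances from $K$. Take an associated partition of unity with $\abs{\nabla^l\partial_t^m\varphi_Q}\le Cr_Q^{-l-2m}$, and points $X_Q\in K$ nearest to $Q$. Put $\tilde f=f$ on $K$ and $\tilde f=\sum_Q\varphi_Qp_{X_Q}$ elsewhere.

Let $Y\notin K$, and let $Y'\in K$ be nearest to $Y$. Near $Y$ we have $\tilde f-p_{Y'}=\sum_Q\varphi_Q(p_{X_Q}-p_{Y'})$. Applying \eqref{eq:Whitney} to these differences and to $p_{Y'}-p_X$, we get for each $X\in K$
\[
\abs{\nabla^l\partial_t^m(\tilde f-p_X)(Y)}=o\bigl(d(X,Y)^{2-l-2m}\bigr)\qquad\text{as }Y\to X,\quad l+2m\le2.
\]
By \eqref{eq:Whitney}, the same holds for $Y\in K$ if the derivatives of $\tilde f$ at $Y$ are read as those of $p_Y$. These estimates show that $\nabla\tilde f$, $\nabla^2\tilde f$, and $\partial_t\tilde f$ exist on $K$ with these values, and that they and $\tilde f$ are continuous.
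\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
By Lemma \ref{lem:rect}, $\mu$ is concentrated on countably many $C^1$ submanifolds of dimension $k+1$, and at $\mu$-a.e.\ point their tangent planes project isomorphically onto $S\times\R$. Hence $\mu$ is concentrated on countably many sets $N=\graph f\subset U\times I$, where $f\in C^1(O;T^\perp)$ and $O\subset T\times\R$ is bounded and open.

Fix one of them. The measure $\mu|_N$ is the image of $\rho\,dy\,dt$ under $(y,t)\mapsto(y+f(y,t),t)$, for some measurable $\rho\ge0$. By the uniqueness of disintegration, for a.e.\ $t$ the restriction of $\wt{V_t}$ to $\graph f(\cdot,t)$ is the image of $\rho(\cdot,t)\,dy$.

Put $E=\{\rho>0\}$. For a.e.\ $t$, Theorem \ref{thm:static}\,(1) applies to $V_t$. Thus, for a.e.\ $y\in E_t$, the point $y+f(y,t)$ lies on one of countably many $C^2$ submanifolds. At almost all of these points the submanifold has the same tangent plane as $\graph f(\cdot,t)$, and so it is locally the graph of a $C^2$ function over $T$. This verifies the hypothesis of Lemma \ref{lem:Whitney}. Applying the lemma with $\varepsilon=1/i$, $i=1,2,\dots$, we cover $\mu$-almost all of $N$ by classical graphs. This proves (1).

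A classical function $f$ is of class $C^1$ in $(y,t)$. The tangent plane of its graph agrees with that of $R$ at $\mu$-a.e.\ point of the graph, and therefore contains $(v,1)$. This is \eqref{eq:velocity}, and (2) follows. Assertion (3) is Theorem \ref{thm:static}\,(2), applied to $V_t$ and $M=\graph f(\cdot,t)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:forcing}]
The family is a rectifiable flow with velocity $v=h+u^\perp$, so Theorem \ref{thm:flow} applies. Let $f$ be one of the functions in part (1) of that theorem. At a point of its graph, the linear map $\ell(b)=T^\perp b-\nabla_{Tb}f$ vanishes on the tangent plane of $\graph f(\cdot,t)$ and is the identity on $T^\perp$. The mean curvature vector $H$ of $\graph f(\cdot,t)$ is the normal component of $\sum g^{il}\partial_{il}f\in T^\perp$. By parts (2) and (3) of the theorem, $\mu$-almost everywhere on the graph,
\[
\partial_tf=\ell(h+u^\perp)=\ell(H)+\ell(u)=\sum_{i,l=1}^kg^{il}\partial_{il}f+T^\perp u-\nabla_{Tu}f.\qedhere
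\]
\end{proof}

\begin{remark}
For $k=n-1$, parts (1) and (2) of Theorem \ref{thm:flow} remain true if $\delta V_t$ is replaced by $\delta_FV_t$ in Definition \ref{def:flow}. In the matrix $M$ of Lemma \ref{lem:rect} one replaces $S$ by $B_F(\nu)$, whose rows span $S$, and one uses Theorem \ref{thm:aniso} in place of Theorem \ref{thm:static}\,(1).
\end{remark}

\end{document}
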